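# Finite-dimensional Busemann G-spaces are manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Busemann's conjecture of 1955: every finite-dimensional G-space is a topological manifold. We verify both conditions of the Edwards–Quinn recognition theorem, using no curvature, convexity or differentiability hypothesis.

## 1. Introduction

Write $|xy|$ for distance. A point $y$ lies *between* $x$ and $z$ if the three points are distinct and $|xy|+|yz|=|xz|$. A metric space $X$ is a *G-space* [Bu] if:

1. closed bounded sets are compact;
2. between any two distinct points there is a third;
3. each point has a neighbourhood such that, for all $x\ne y$ in it, $y$ lies between $x$ and some $z$;
4. if $y$ lies between $x$ and $z_k$ for $k=1,2$, and $|yz_1|=|yz_2|$, then $z_1=z_2$.

**Main Theorem (Busemann's conjecture).** *Every G-space of finite topological dimension is a topological manifold.*

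**Previous results.** The conjecture was known in dimensions at most 2 (Busemann [Bu]), 3 (Krakus [K]) and 4 (Thurston [T]). In higher dimensions it was known only under additional hypotheses:

- Alexandrov curvature bounds (Berestovskii; see [Be, FG1]);
- continuous differentiability of the distance (Pogorelov [Po]);
- Busemann nonpositive curvature (Andreev [An]);
- semiconcavity or semiconvexity of squared distances (Fujioka–Gu [FG1]);
- convexity of small balls (Fujioka–Gu [FG2]).

We prove the following two statements. The second is the resolution conjecture for G-spaces stated in [HR].

**Theorem A.** *A G-space of finite dimension $n\ge5$ has the disjoint disks property.*

**Theorem B.** *A G-space of finite dimension $n\geq5$ has Quinn index $1$.*

We do not address Busemann's separate question of whether every G-space is finite-dimensional.

**Topological results used.** A *generalized manifold* is a Euclidean neighbourhood retract that is an integral homology manifold. The *disjoint disks property* (DDP) says that any two maps of a 2-disk can be approximated by maps with disjoint images.

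- **(T1)** An $n$-dimensional G-space is a generalized $n$-manifold. Its small metric spheres are compact generalized $(n-1)$-manifolds, homotopy equivalent to the standard sphere $\mathbb S^{n-1}$ [T, Gu].
- **(T2)** A connected generalized manifold $Y$ has an index $i(Y)\in1+8\mathbb Z$. The index is multiplicative under products, is unchanged on passing to connected open subsets, and equals $1$ for manifolds. In dimension at least 5, $Y$ is resolvable if and only if $i(Y)=1$ [Q1, Q2].
- **(T3)** A resolvable generalized manifold of dimension at least 5 with the DDP is a manifold (Edwards; see [D2, DH]).
- **(T4)** Suppose that, in a compact ANR $Y$, any path and any map of a 2-disk can be approximated by maps with disjoint images. Then $Y\times\mathbb R$ has the DDP [D1].
- **(T5)** A Serre microfibration with weakly contractible fibres is a Serre fibration [We]. The restriction of a product projection to an open subset is a microfibration.

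The results we need from controlled algebra are stated in §4.

**Idea of Theorem B.** Let $S$ be the unit sphere about $o$, with antipodal map $\sigma$. The triangle inequality gives $|wx|+|\sigma w,x|\ge2$. In [FG1], semiconcavity supplies the reverse inequality to first order as $x\to o$. Lemma 2.2 shows that a homotopical substitute holds in every G-space: the "hemisphere" $\{w\in S:|wx|>1\}$ is approximately complementary to its antipode.

We use these hemispheres to define a transform of chain complexes, modelled on the Radon and Fourier–Sato transforms of sheaves. It produces a Poincaré pair over $S$, with duality twisted by $\sigma$, whose signature is $\pm1$ and whose boundary consists of $|i(X)|$ identical summands. Since $\sigma$ is free, such a signature must be divisible by $i(X)$.

## 2. Two distance functions

Let $X$ be a finite-dimensional G-space and fix $o\in X$. Rescale so that segments with endpoints in $B(o,10)$ are unique and extend uniquely, as segments, by length 100 at both ends. By compactness, segments and their extensions depend continuously on their distinct endpoints.

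Write $S(p,\rho)$ for a metric sphere and $\pi_p^\rho$ for radial projection onto it. For $p\in\bar B(o,1)$ and $\rho\le1$, this sphere is a retract of an open subset of $X$, and so is locally contractible.

**Lemma 2.1.** *Let $p\ne q$ lie in $\bar B(o,1)$, let $0<\rho\le1$, and put $v(y)=|qy|$ on $S(p,\rho)$. Then $v$ has a unique minimum point $y_-$ and a unique maximum point $y_+$. There are self-maps $h_t$ of $S(p,\rho)$, for $|t|\le\rho/4$, depending continuously on $(t,q)$, such that:*

- *$h_0=\mathrm{id}$, and $h_t$ fixes $y_\pm$ and moves points by at most $6|t|$;*
- *for $y\ne y_\pm$ and $t\ne0$, the number $v(h_ty)-v(y)$ is nonzero and has the sign of $t$.*

*If $\min v<c<\max v$, then $\{v>c\}$ and $\{v<c\}$ are contractible.*

*Proof.* By the triangle inequality, $y_\pm$ are the two points of the sphere on the extended segment through $p$ and $q$.

Let $y'$ be the point on the ray from $q$ through $y$ with $|qy'|=(1+t)|qy|$; put $y'=q$ if $y=q$. Then $|yy'|\le3|t|<\rho$, so we may define $h_ty=\pi_p^\rho(y')$. We have
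$$|y',h_ty|=\big||py'|-|py|\big|\le|yy'|.$$
Suppose $y'\ne y$ and equality holds. Then $p$, like $q$, lies on the extended segment through $y$ and $y'$, so $y=y_\pm$. For every other $y$, the first move changes the distance to $q$ by exactly $|yy'|$, and the second changes it by strictly less. This proves the assertions about $h_t$.

Fix $t>0$ and $c<c'<\max v$. On the compact set $\{c\le v\le c'\}$, the function $v\circ h_t-v$ has a positive lower bound. So a high iterate of $h_t$ maps $\{v>c\}$ into $\{v>c'\}$, and this iterate is homotopic to the identity within $\{v>c\}$. If $c'$ is close to $\max v$, then $\{v>c'\}$ is a small neighbourhood of $y_+$ and contracts in $\{v>c\}$. The argument for $\{v<c\}$ is symmetric. ∎

Put $S=S(o,1)$, and let $\sigma$ be its antipodal map, a free involution. Sizes in $S$ will be measured in the $\sigma$-invariant metric $\max(|ww'|,|\sigma w,\sigma w'|)$. The notation $|\cdot\,\cdot|$ always refers to the metric of $X$.

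Consider spaces equipped with maps to $S$. A map between two such spaces is an *$\varepsilon$-equivalence* if it is a singular chain equivalence with the following property. The chain map, a homotopy inverse and the two chain homotopies all send each simplex to a chain whose image in $S$ lies within $\varepsilon$ of the image of that simplex.

For $0<|ox|<1/4$, put
$$U_x=\{w\in S:|\sigma w,x|<1\},\qquad V_x=\{w\in S:|wx|>1\}.$$
Since $|w,\sigma w|=2$, we have $U_x\subset V_x$.

**Lemma 2.2.** *The inclusion $U_x\subset V_x$ is an $\varepsilon(x)$-equivalence over $S$, where $\varepsilon(x)\to0$ as $x\to o$.*

*Proof.* Call such a family of maps a *small equivalence*. Small equivalences satisfy two-out-of-three. They are unaffected by changes of the maps to $S$ that tend uniformly to zero as $x\to o$.

Write $\pi=\pi_o^1$ and $\pi'=\pi_x^{1/2}$. Let
$$V'=\{b\in S(x,\tfrac12):|ob|>\tfrac12\},$$
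mapped to $S$ by $\sigma\pi$. It suffices to show that $\sigma\pi$ is a small equivalence from $V'$ to each of $V_x$ and $U_x$.

*Step 1: the map $V'\to V_x$.* Consider the open set
$$\mathcal R=\{(a,b)\in S\times S(x,\tfrac12):|ab|>\tfrac32\}.$$
For fixed $a$, the maximum of $|ab|$ is $|ax|+\frac12$. For fixed $b$, the maximum is $|ob|+1$, attained at $a=\sigma\pi b$. In both cases the minimum is less than $\frac32$. Thus the two projections of $\mathcal R$ have images $V_x$ and $V'$, and their fibres are contractible by Lemma 2.1.

By (T5), both projections induce trivial Kan fibrations of singular sets. A trivial Kan fibration has a section and a fibrewise deformation onto that section. So each projection is a $0$-equivalence when $\mathcal R$ is mapped to $S$ through that projection.

The two resulting maps $\mathcal R\to S$ are $a$ and $\sigma\pi b$. They become uniformly close as $x\to o$. Indeed, a limiting pair satisfies $|ao|=1$, $|ob|=\frac12$ and $|ab|\ge\frac32$, which forces $a=\sigma\pi b$.

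It follows that the section $b\mapsto(\sigma\pi b,b)$ is a small equivalence. So is its composite with the first projection, which is $\sigma\pi:V'\to V_x$.

*Step 2: the map $V'\to U_x$.* We show that $\pi$ and $\pi'$ are inverse homotopy equivalences between $V'$ and $\sigma U_x=\{w\in S:|wx|<1\}$. For $b\in V'$ and $w\in\sigma U_x$,
$$|\pi b,x|\le(1-|ob|)+\tfrac12<1,\qquad |\pi'w,o|\ge1-(|wx|-\tfrac12)>\tfrac12 .$$
So the maps have the stated ranges. As $z$ runs along $[w,\pi'w]$,
$$|\pi z,x|\le\big|1-|oz|\big|+|zx|\le|wz|+|zx|=|wx|<1 .$$
As $z$ runs along $[b,\pi b]$,
$$|\pi'z,o|\ge|oz|-\big||zx|-\tfrac12\big|\ge|oz|-|zb|=|ob|>\tfrac12 .$$
This gives homotopies $\mathrm{id}\simeq\pi\pi'$ in $\sigma U_x$ and $\mathrm{id}\simeq\pi'\pi$ in $V'$. The same formulas are defined on the whole spheres and are stationary when $x=o$. By compactness, their tracks become uniformly small as $x\to o$. ∎

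## 3. Proof of Theorem A

Here $d=\dim S\ge4$. Fix $q\in S$ and $0<c<2$, and apply Lemma 2.1 to $v(y)=|qy|$ on $S$. Put
$$E=\{v=c\},\qquad H_+=\{v\ge c\},\qquad H_-=\{v\le c\}.$$

**Lemma 3.1.** *The set $E$ is arcwise connected. If $\alpha\subset E$ is an arc, then every map of a 2-disk into $S$ can be approximated by maps missing $\alpha$.*

*Proof.* Let $\alpha$ be empty or an arc in $E$. For open $O\subset S$, Alexander duality gives
$$H_k(O,O\setminus\alpha)\cong\check H_c^{d-k}(O\cap\alpha)=0\qquad(k\le2).\tag{1}$$
Fix $z\in E$. We claim that every open neighbourhood $O$ of $z$ contains an open neighbourhood $O'$ such that:

- (a) the inclusions $(O'\setminus\alpha)\cap H_\pm\to(O\setminus\alpha)\cap H_\pm$ are null-homotopic;
- (b) the map $H^1(O\setminus\alpha;\mathbb Z)\to H^1(O'\setminus\alpha;\mathbb Z)$ is zero;
- (c) every locally constant function on $(O\setminus\alpha)\cap E$ is constant on $(O'\setminus\alpha)\cap E$.

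For (a), choose $t>0$ and a neighbourhood $O_1$ of $z$ such that $h_s(O_1)\subset O$ for $|s|\le t$ and $h_{\pm t}(O_1)\subset H_\pm\setminus E$. Choose $O'$ contractible in $O_1$. First apply $h_{\pm s}$ for $0\le s\le t$; this moves $H_\pm$ off $E$ immediately. Then apply the image under $h_{\pm t}$ of the contraction of $O'$.

Property (b) follows from (1) and local contractibility.

For (c), it suffices to treat integer-valued functions. Use the Čech Mayer–Vietoris sequence for the closed cover of $O\setminus\alpha$ given by $H_+$ and $H_-$. After shrinking $O$ as in (b), the function becomes a difference of locally constant functions on the two halves. After shrinking again as in (a), both of these are constant.

Take $\alpha=\emptyset$. By (c), quasicomponents of open subsets of $E$ are open, so $E$ is locally connected. The sets $H_\pm$ are connected by Lemma 2.1, and $H^1(S)=0$. So $E$ is connected by Mayer–Vietoris. Thus $E$ is a Peano continuum and is arcwise connected.

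Now let $\alpha$ be an arc and take $O$ connected. By (1), $O\setminus\alpha$ is connected. By (a), its universal cover has sections over both sets $(O'\setminus\alpha)\cap H_\pm$. Over $E$, the sections differ by a locally constant function with values in the deck group. By (c), this function is constant on a smaller neighbourhood $O''$. After translating one section, we can glue the two to a section over $O''\setminus\alpha$. Hence loops in $O''\setminus\alpha$ contract in $O\setminus\alpha$.

By (1), $\alpha$ is also nowhere dense and separates no connected open set. Given a map of a disk, take a fine triangulation. We can then move its vertices, edges and faces off $\alpha$, in that order, by small changes. ∎

Any two distinct nearby points $y,y'\in S$ are joined by a small path. By the intermediate value theorem, this path contains a point $q$ with $|qy|=|qy'|=c>0$. The corresponding set $E$ is small and contains an arc from $y$ to $y'$.

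Consequently, every path in $S$ can be approximated by a path in a finite union of arcs as in Lemma 3.1. A disk can be pushed off these arcs one at a time. By (T4), the open set
$$B(o,1)\setminus\{o\}\cong S\times\mathbb R$$
has the DDP. Such punctured balls cover $X$, and the DDP is a local property of ANRs. This proves Theorem A. ∎

## 4. Controlled algebra

Coefficients are real unless stated otherwise.

### 4.1. Conventions

A *module over* a compact metric space $K$ is a vector space $M=\bigoplus_{y\in K}M(y)$ with finitely many nonzero summands. The summands may be infinite-dimensional. We call $y$ the *label* of $M(y)$. The *propagation* of a linear map is the largest distance between labels joined by a nonzero component.

Let $C(K)$ denote the complex spanned by singular simplices of diameter less than a small mesh $\delta$. Label each simplex by a nearby point of a finite $\delta$-net. For open $O\subset K$, let $C(O)$ be the subcomplex spanned by the simplices contained in $O$. Subdivision gives a chain deformation from all singular chains to these, without enlarging supports.

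We work with sequences of modules indexed by $j$, identifying sequences of maps that agree for large $j$. A sequence of maps is *controlled* if its propagation tends to zero. Given positive numbers $\eta_j\to0$, it is *fine* if its propagation is $o(\eta_j)$.

Complexes, chain maps, homotopies and equivalences are taken in the resulting additive categories. In particular, estimates are required in each degree separately. A complex is *finite* if it is bounded, independently of $j$, and finite-dimensional for each $j$. We usually suppress $j$, and the degree shifts in duality maps.

We use two elementary facts.

- **(F1)** Suppose a chain map respects degreewise split filtrations that are bounded below and finite in each degree. If it is an equivalence on each filtration quotient, it is an equivalence. Indeed, its cone splits as the sum of the contractible quotients.
- **(F2)** If $gf$ and $hg$ are equivalences, then so are $f$, $g$ and $h$.

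### 4.2. Poincaré pairs

The ordinary dual of a module is given by $M^*(y)=M(y)^*$. **Over $S$, we use instead the twisted dual**
$$M^*(w)=M(\sigma w)^*.$$

We use Ranicki's symmetric Poincaré complexes [R1, R2]. Since 2 is invertible, they can be described as follows. An $m$-dimensional *Poincaré complex* is a bounded-below complex $D$ with a transposition-invariant cycle $\phi\in(D\otimes D)_m$ whose slant map $D^*\to D$ is an equivalence.

A *Poincaré pair* is a map $\partial M\to M$ from a Poincaré complex, together with an invariant chain in $M\otimes M$ bounding the image of its cycle, such that the induced map $M^*\to M/\partial M$ is an equivalence. Here $M/\partial M$ means the mapping cone. All slant maps must be morphisms of the category in question.

Infinite-dimensional complexes cause no difficulty. A slant map factors through a finite subcomplex, so a Poincaré complex or pair is finitely dominated. It is therefore equivalent to a finite one over the idempotent completion [R3].

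A *Lagrangian quotient* of a Poincaré pair is a map of pairs
$$p:(\partial M\to M)\longrightarrow(\partial N\to N)$$
such that $p\otimes p$ kills both structure tensors, and the sequences
$$(\partial N)^*\to\partial M\to\partial N,\qquad N^*\to M/\partial M\to N/\partial N$$
are homotopy fibre sequences with their zero composites. In other words, it is a Poincaré triad with zero structure tensors on $\partial N$ and $N$.

Two Lagrangian quotients $N_0,N_1$ can be glued along $M$, by the usual union of Poincaré triads [R1, Chapter 1]. The result is a Poincaré pair $(Z,\partial Z)$ of dimension one higher. Here $Z$ is the double mapping cylinder of
$$N_0\leftarrow M\to N_1,$$
and $\partial Z$ is defined likewise. The structure tensors are the images of the product tensors on $M\otimes C_*([0,1])$ and $\partial M\otimes C_*([0,1])$.

### 4.3. Quinn's obstruction

We use the following standard results for a compact connected oriented generalized $d$-manifold $\Sigma$ with $d\ge5$.

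- **(C1)** $\Sigma$ satisfies Poincaré duality over itself with arbitrarily small propagation. That is, for small mesh, $C(\Sigma)$ is equivalent to a finite complex, and cap product with a fundamental cycle is an equivalence, with all maps and homotopies of small propagation [Q1; BFMW, Proposition 4.5].
- **(C2)** For small $\varepsilon$ and sufficiently small $\delta$, the group of $d$-dimensional quadratic Poincaré $\mathbb Z$-complexes over $\Sigma$ of propagation $<\delta$, modulo cobordisms of propagation $<\varepsilon$, is $H_d(\Sigma;\mathbb L)$ [PQR, §§3–5]. Here $\mathbb L$ is the periodic quadratic surgery spectrum.
- **(C3)** For a degree-one normal map from a closed manifold to $\Sigma$, the component of its controlled surgery obstruction in $H_d(\Sigma;L_0(\mathbb Z))=\mathbb Z$ is Quinn's obstruction. It vanishes if and only if $i(\Sigma)=1$ [Q1; Q2; BFMW; R2, §25].

**Proposition 4.1.** *Suppose that $\Sigma\simeq\mathbb S^d$, where $d\ge5$ is odd. There is an odd integer $q\ge1$, equal to $1$ only if $i(\Sigma)=1$, with the following property. With arbitrarily small propagation over $\Sigma$, there is a finite $(d+1)$-dimensional Poincaré pair $(W,\partial W)$ with*
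$$\partial W=A\oplus B^{\oplus q}$$
*as an orthogonal sum, where $A$ is equivalent to $C(\Sigma)$ with small propagation and $H_*(B)=0$. The degrees of these complexes are bounded in terms of $d$.*

*Proof.* A degree-one homotopy equivalence $f:\mathbb S^d\to\Sigma$, equipped with trivial bundles, is a normal map. Let $A$ be a finite symmetric complex of $\Sigma$. Let $A_0$ be the symmetric complex of a fine triangulation of $\mathbb S^d$, labelled through $f$.

The complex $A_0$ represents the image of the symmetric L-theory fundamental class of $\mathbb S^d$. So $E_8\otimes A_0$ generates
$$H_d(\Sigma;\mathbb L)\cong L_0(\mathbb Z)\oplus L_d(\mathbb Z)=\mathbb Z .$$
Write the controlled surgery obstruction of $f$ as $m$ times this generator. Its symmetrization is $[A_0]-[A]$, since the surgery kernel is the orthogonal complement of $A$ in $A_0$.

Over $\mathbb R$, the form $E_8$ is a sum of eight copies of $\langle1\rangle$. By (C2), $A$ is therefore cobordant to $(1-8m)A_0$, with arbitrarily small propagation. Put $q=|1-8m|$. If $q=1$, then $m=0$, and $i(\Sigma)=1$ by (C3).

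Finally, perform algebraic surgery on one vertex of $A_0$. This adds generators in degrees $1$ and $d-1$, labelled at that vertex, which kill $H_0$ and $H_d$. The result is acyclic and is cobordant to $A_0$ with small propagation. Take it, with the appropriate sign, as $B$. ∎

### 4.4. Divisibility of twisted signatures

A controlled twisted Poincaré pair $Z$ over $S$ gives an ordinary real Poincaré pair $Z_j$ for large $j$, by passing to a finite model and forgetting labels. In dimensions divisible by four, let $\operatorname{sign}Z_j$ be the signature of the form on its middle relative cohomology.

The next lemma is a controlled version of the vanishing of the equivariant signature of a free involution.

**Lemma 4.2.** *Let $Z$ be such a pair, of dimension divisible by four. Suppose that $\partial Z$ is equivalent to $F^{\oplus q}$, where $F$ is a twisted Poincaré complex and $q$ is odd. Then $q$ divides $\operatorname{sign}Z_j$ for all large $j$.*

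*Proof.* Let $\mathcal B$ be the category of sequences of finite-dimensional modules over $S$, with controlled morphisms and twisted duality. For closed invariant $K\subset S$, let $\mathcal B_K$ be the full subcategory of objects whose labels lie within $o(1)$ of $K$.

If $K\subset K'$, then $\mathcal B_K\subset\mathcal B_{K'}$ is a Karoubi filtration. The required decompositions split a module according to whether its labels lie within $s_j$ of $K$, where $(s_j)$ ranges over null sequences. Such a filtration induces a long exact sequence of $L^{\langle-\infty\rangle}$-groups [CP, §4].

Cover $S$ by closed sets $D_1,\sigma D_1,\dots,D_s,\sigma D_s$ with $D_l\cap\sigma D_l=\emptyset$. Put $K_l=\bigcup_{k\le l}(D_k\cup\sigma D_k)$.

Every object of $\mathcal B_{K_l}/\mathcal B_{K_{l-1}}$ is the sum of an object labelled within $o(1)$ of $D_l$ and one labelled within $o(1)$ of $\sigma D_l$. There are no nonzero morphisms between these two kinds of object, and duality interchanges them. The quotient is thus a product of two categories interchanged by duality, so all its L-groups vanish.

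By induction, $L_*^{\langle-\infty\rangle}(\mathcal B)=0$. All decorations agree after inverting 2, by the Rothenberg sequences [R4]. Hence every twisted Poincaré complex over the idempotent completion bounds after multiplication by a power of 2. In particular, a closed one has signature zero for large $j$.

Choose a pair $N$ with boundary $F^{\oplus2^a}$. Glue $2^a$ copies of $Z$ to $q$ copies of $-N$. The result is closed, so Novikov additivity gives
$$2^a\operatorname{sign}Z_j=q\operatorname{sign}N_j$$
for large $j$. Since $q$ is odd, the lemma follows. ∎

## 5. Proof of Theorem B

The $\ell^2$-product $X\times\mathbb R^k$ is a G-space, since its segments are pairs of constant-speed segments. By (T2), it has the same index as $X$. We may therefore assume that
$$d=\dim S\ge5,\qquad d\equiv1\pmod4 .$$
Since $S\times\mathbb R$ is homeomorphic to an open subset of $X$, we have $i(X)=i(S)$. It remains to prove that the integer $q$ which Proposition 4.1 associates with $S$ is $1$.

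### 5.1. Choice of scales

Choose $r_j\to0$ with $0<r_j<1/4$, and put $\Sigma_j=S(o,r_j)$. Each $\Sigma_j$ is homeomorphic to $S$.

For $x\in\Sigma_j$, apply Lemma 2.1 to the function $w\mapsto|wx|$ on $S$. Its extreme values are $1\pm r_j$. By compactness, there is $0<\eta_j<r_j/200$ such that $h_{\pm r_j}$ changes $|wx|$ by at least $100\eta_j$ whenever $x\in\Sigma_j$ and $\big||wx|-1\big|\le r_j/2$. The word *fine* will refer to this sequence $\eta_j$.

For $|t|\le20$, $x\in\Sigma_j$ and $w\in S$, define
$$
\begin{aligned}
V(x,t)&=\{w'\in S:|w'x|>1-t\eta_j\},\\
U(x,t)&=\{w'\in S:|\sigma w',x|<1+t\eta_j\}\subset V(x,t),\\
\Omega(w,t)&=\{x'\in\Sigma_j:|wx'|>1-t\eta_j\}.
\end{aligned}
$$
These sets increase with $t$, and they are contractible by Lemma 2.1.

For $t\le t'$, the homotopy $h_s$, $0\le s\le r_j$, preserves both $V(x,t)$ and $V(x,t')$. Its final map sends the latter into the former. The homotopy $\sigma h_{-s}\sigma$ does the same for the sets $U$. Combining this with Lemma 2.2, which treats $t=0$, we obtain:

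> **(∗)** For $t\le t'$, the inclusions $U(x,t)\subset U(x,t')$, $V(x,t)\subset V(x,t')$ and $U(x,t)\subset V(x,t)$ are $o(1)$-equivalences over $S$, uniformly in $x\in\Sigma_j$.

Let $C=C(S)$, with a mesh depending on $j$, and let $z\in C_d$ be a fundamental cycle. By (C1), we can choose the mesh so small that $C$ is fine and cap product with $z$ is a fine equivalence for the ordinary duality.

Since $d$ is odd and $\sigma$ is free, $\sigma$ has degree $+1$. By averaging, we may assume $\sigma z=z$. Let $\Delta$ be the Alexander–Whitney diagonal, and define $\zeta\in(C\otimes C)_d$ to be the average of $(1\otimes\sigma)\Delta z$ and its transpose.

The standard homotopy between $\Delta$ and its transpose is supported within each simplex. Together with $\sigma z=z$, this shows that the slant map of $\zeta$ is finely homotopic to $c\mapsto\sigma(c\cap z)$. Thus $(C,\zeta)$ is a twisted Poincaré complex, and $\zeta:C^*\to C$ is a fine equivalence.

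Finally, apply Proposition 4.1 to each $\Sigma_j$. This gives a finite fine Poincaré pair $(W,\partial W)$ with $\partial W=A\oplus B^{\oplus q}$, and a fine equivalence $A\to C(\Sigma_j)$. Replacing $W$ by a mapping cylinder, we may assume that $\partial W\subset W$ is degreewise split and preserves labels. Let $\epsilon:A\to\mathbb R$ be the augmentation pulled back from $C(\Sigma_j)$.

### 5.2. The transform

Put $K(x,t)=\big(C/C(V(x,t))\big)^*\subset C^*$.

**Lemma 5.1.** *For $|t|\le10$, the map $\zeta$ restricts to a controlled equivalence*
$$K(x,t)\to C(V(x,1-t)),$$
*uniformly in $x$.*

*Proof.* A cochain in $K(x,t)$ is supported on simplices meeting $\{w:|wx|\le1-t\eta_j\}$. Its image under $\zeta$ lies within $o(\eta_j)$ of the antipode of that set, and hence in $U(x,1-t)$.

In the same way, a fine homotopy inverse of $\zeta$ sends $C(U(x,s))$ into $K(x,-s-1)$. We obtain maps
$$K(x,t)\to C(U(x,1-t))\to K(x,t-2)\to C(U(x,3-t)).$$
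The fine homotopies also restrict, and show that both double composites are homotopic to inclusions. These inclusions are controlled equivalences by (∗) and its dual.

By (F2), the first map is a controlled equivalence. Compose it with $U(x,1-t)\subset V(x,1-t)$ and use (∗) again. All estimates are independent of $x$. ∎

Let $D$ be a bounded-below fine complex over $(\Sigma_j)$. Regard $D\otimes C$ as a complex over $S$, using only the labels of $C$. Maps acting only on $D$ then have propagation zero. For $|a|\le10$, define
$$P^a(D)=\bigoplus_{k,x}D_k(x)\otimes C\big(V(x,a-\tanh k)\big)\subset D\otimes C.$$

This is a subcomplex. Indeed, the differential of $D$ moves $x$ by $o(\eta_j)$, while lowering $k$ relaxes the defining inequality by a fixed positive multiple of $\eta_j$. Similarly, since $|\tanh k|<1$, any fine map $D\to D'$ of any degree sends $P^a(D)$ into $P^{a+2}(D')$.

Put
$$P(D)=P^2(D),\qquad Q(D)=(D\otimes C)/P(D).$$
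Let $\widetilde C$ be the kernel of the augmentation $C\to\mathbb R$.

**Lemma 5.2.**

1. *The inclusions $P^a(D)\subset P^b(D)$ are controlled equivalences. For $|a|\le4$, a fine equivalence $D\to D'$ induces a controlled equivalence $P^a(D)\to P^{a+2}(D')$.*
2. *Let $D,D'$ be finite, and let $\phi\in D\otimes D'$ have fine slant map. Then $\phi\otimes\zeta$ vanishes in $Q(D)\otimes Q(D')$. If $\phi$ is a cycle and $D^*\to D'$ is a fine equivalence, then the resulting map $Q(D)^*\to P(D')$ is a controlled equivalence.*
3. *The map $\epsilon\otimes1:P(A)\to C$ is a controlled equivalence.*
4. *For finite $D$ and large $j$, the maps $P(D)\to D$ and $D\otimes\widetilde C\to Q(D)$ induce isomorphisms on ordinary homology.*

*Proof.* (1) Filter by degree in $D$. On each quotient, the inclusion is a direct sum of the uniformly controlled equivalences in (∗). Apply (F1).

For the second assertion, the given map and its inverse induce
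$$P^a(D)\to P^{a+2}(D')\to P^{a+4}(D)\to P^{a+6}(D').$$
Both double composites are homotopic to inclusions. Apply (F2).

(2) We have
$$Q(D)^*=\bigoplus_{k,x}D_k(x)^*\otimes K(x,2-\tanh k).$$
Place $D_k^*$ in degree $-k$, and note that
$$1-(2-\tanh k)=-1-\tanh(-k).$$
By Lemma 5.1 and (F1), the map $1\otimes\zeta$ is therefore a controlled equivalence $Q(D)^*\to P^{-1}(D^*)$.

The map $\phi\otimes1$ sends $P^{-1}(D^*)$ into $P^1(D')\subset P(D')$. This proves the vanishing assertion. The equivalence assertion follows from (1).

(3) By (1), it suffices to treat the map $P^4(C(\Sigma_j))\to C$. Interchange the roles of the two spheres, and define the subcomplex
$$\widehat P^{\,b}=\bigoplus_{k,w}C\big(\Omega(w,b-\tanh k)\big)\otimes C_k(w)\subset C(\Sigma_j)\otimes C.$$
Filter it by degree in $C$. Since each $\Omega(w,t)$ is contractible, augmentation of the first factor is an equivalence of propagation zero on each quotient. By (F1), $\widehat P^{\,b}\to C$ is a controlled equivalence.

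All simplices lie within $o(\eta_j)$ of their labels. Hence there are inclusions
$$P^4(C(\Sigma_j))\subset\widehat P^{\,6}\subset P^8(C(\Sigma_j))\subset\widehat P^{\,10}.$$
Both double composites are controlled equivalences, so (F2) proves the claim.

(4) Filter by degree in $D$ and use the contractibility of $V(x,t)$. ∎

### 5.3. A pair with $q$ equal boundary summands

Consider the twisted Poincaré pair
$$(M,\partial M)=(W\otimes C,\ \partial W\otimes C),$$
of dimension $2d+1$. We construct two Lagrangian quotients of it.

*The first quotient* is $(Q(W),Q(\partial W))$. Lemma 5.2(2) shows that both structure tensors vanish in it. It also gives the two required fibre sequences, when applied to
$$(D,D')=(\partial W,\partial W)\quad\text{and}\quad(D,D')=(W,W/\partial W).$$
Here we may use the actual quotient $W/\partial W$, since the inclusion is degreewise split.

*The second quotient* comes from linear algebra, with the labels of $W$ forgotten. Extend $\epsilon$ by zero on the copies of $B$. Since $H_*(\partial W)=H_*(\mathbb S^d)$, the map $\epsilon:\partial W\to\mathbb R$ is a Poincaré pair with zero tensor on $\mathbb R$. Hence
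$$\overline W=W\cup_{\partial W}\mathbb R$$
is a closed real Poincaré complex of dimension $d+1\equiv2\pmod4$.

Its middle form is skew-symmetric, so $H^*(\overline W)$ has a graded Lagrangian subspace. Let $Y$ be the dual of this subspace, with zero differential. Choosing representing cocycles gives a chain map $\overline W\to Y$. This map kills the structure tensor, and
$$Y^*\to\overline W\to Y\tag{2}$$
is a fibre sequence.

Thus $(\mathbb R\to Y)$ is a Lagrangian quotient of $(\partial W\to W)$ over $\mathbb R$. Tensoring with $(C,\zeta)$ gives a Lagrangian quotient $(C\to Y\otimes C)$ of $M$. It is controlled over $S$ because all maps on the first factor have propagation zero.

Glue the two quotients. We obtain a twisted Poincaré pair $(Z,\partial Z)$ of dimension $2d+2\equiv0\pmod4$, where
$$
\begin{aligned}
Z&=\operatorname{Cyl}\big(Q(W)\leftarrow W\otimes C\to Y\otimes C\big),\\
\partial Z&=\operatorname{Cyl}\big(Q(\partial W)\leftarrow\partial W\otimes C\to C\big),
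\end{aligned}
$$
and $\operatorname{Cyl}$ denotes the double mapping cylinder.

The boundary splits orthogonally according to $\partial W=A\oplus B^{\oplus q}$. The summand belonging to $A$ is equivalent to the cone of $P(A)\to C$, which is controlled contractible by Lemma 5.2(3). Each of the other $q$ summands is
$$F=\operatorname{Cyl}\big(Q(B)\leftarrow B\otimes C\to0\big).$$
By Lemma 4.2,
$$q\mid\operatorname{sign}Z_j\qquad\text{for all large }j.\tag{3}$$

### 5.4. The signature is $\pm1$

Fix a large $j$ and forget all labels. By Lemma 5.2(4), the homology groups below are finite-dimensional and lie in a range of degrees independent of $j$.

The complex $F$ is equivalent to a shift of $P(B)$, so it is acyclic by Lemma 5.2(4). Hence $\partial Z$ is acyclic, and the graded pairing on
$$H=H^*(Z/\partial Z)$$
is nondegenerate.

Put $T=\operatorname{cone}(W\to Y)$ and $\partial T=\operatorname{cone}(\partial W\to\mathbb R)$. Augmenting $C$, and sending the $Q$-terms to zero, defines a surjective map of pairs
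$$u:(Z,\partial Z)\to(T,\partial T).$$
Augmentation kills $\zeta$, because $\zeta$ has positive degree. So $u$ kills the structure tensors. It follows that
$$I=u^*H^*(T/\partial T)\subset H$$
is a graded isotropic subspace.

We now count total dimensions. Let $y=\dim Y$. The complex $T/\partial T$ is equivalent to $\operatorname{cone}(\overline W\to Y)$. By (2), its homology has total dimension $y$.

The kernel of $Z\to T$ is
$$\operatorname{Cyl}\big(Q(W)\leftarrow W\otimes\widetilde C\to Y\otimes\widetilde C\big).$$
By Lemma 5.2(4), the inclusion of $Y\otimes\widetilde C$ into this kernel is a homology isomorphism. The same holds on the boundary, with $\mathbb R$ in place of $Y$. So the fibre of $Z/\partial Z\to T/\partial T$ has the homology of
$$\operatorname{cone}(\mathbb R\to Y)\otimes\widetilde C.$$
Since $H_*(\widetilde C)$ is one-dimensional, this homology has total dimension $y\pm1$.

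The long exact cohomology sequence now gives
$$\dim H=\dim I+(y\pm1)-(y-\dim I)=2\dim I\pm1 .$$
Since $I$ is isotropic and the pairing is nondegenerate, the sign must be plus. Thus $I^\perp/I$ is one-dimensional. It carries a nondegenerate graded pairing, so it lies in the middle degree. Passing from $H$ to $I^\perp/I$ preserves the signature. Therefore
$$\operatorname{sign}Z_j=\pm1 .$$

By (3), $q=1$. Proposition 4.1 gives $i(S)=1$, and hence $i(X)=1$. This proves Theorem B. ∎

## 6. Conclusion

*Proof of the Main Theorem.* Dimensions at most four are covered by [Bu, K, T]. In dimension at least five, $X$ is a generalized manifold by (T1). It is resolvable by Theorem B and (T2), and it has the DDP by Theorem A. By (T3), it is a manifold. ∎

**Corollary.** *In an $n$-dimensional G-space, every sufficiently small open metric ball is homeomorphic to $\mathbb R^n$. If every segment extends to a line, then the whole space is homeomorphic to $\mathbb R^n$.*

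*Proof.* As in [FG2], radial homeomorphisms stretch a Euclidean neighbourhood of the centre over any compact subset. Apply Brown's theorem that a monotone union of open $n$-cells is an open $n$-cell [Br]. ∎
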